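\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{Rem}{Remark}[section]
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathfrak M}
\newcommand{\mm}{\mathfrak m}
\newcommand{\dd}{\mathfrak d}
\newcommand{\1}{\mathbf 1}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{Zaremba's problem for the Jacobi--Perron and Brun algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the analogue of Zaremba's conjecture for the Jacobi--Perron and Brun continued fractions in every dimension $d\ge3$. Every large integer $q$ is the denominator of at least $q^{2(d+1)/3}$ rational points whose partial quotients are bounded in terms of $d$. For Brun's algorithm the exponent can be brought arbitrarily close to $d$. More generally, the corresponding thin orbits satisfy the local--global principle with only finitely many exceptions, for every primitive nonnegative linear form. The proof is elementary. It does not cover $d=2$.

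\noindent\textbf{Bibliography:} 14 titles.
\end{abstract}

\tableofcontents

\part{Introduction}

\section{Historical background}

Zaremba \cite{Za} conjectured that every positive integer is the denominator of a reduced fraction whose partial quotients do not exceed an absolute constant $A$. Bourgain and Kontorovich \cite{BK} proved this for almost all integers, with $A=50$. For $A=5$, Frolenkov and Kan \cite{FK} obtained a positive proportion of the integers and Huang \cite{Hu} obtained almost all of them. A proof of the conjecture itself has recently been presented by Shkredov \cite{Sh} for prime and some other denominators, and by Zhang \cite{Zh} in general. It rests on the relation between the expansions of $a/q$ and $\bar a/q$, where $a\bar a\equiv1\pmod q$.

The conjecture is an instance of the \emph{local--global problem for thin orbits}, surveyed in \cite{Ko}. One is given a thin semigroup $\Gamma$ of integer matrices, a row $u_0$ and a column $v_0$. The question is whether $u_0\Gamma v_0$ contains every large integer that is not excluded by a congruence. The method of \cite{BK} gives such statements for almost all integers. The statement for all large integers is known in few cases. One is that of Soddy sphere packings \cite{KoS}, where arithmetic subgroups are available. It can also fail, as was shown for Apollonian packings in \cite{HKRS} and for some semigroups in $SL_2(\Z)$ in \cite{RS}.

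In higher rank, natural thin semigroups come from multidimensional continued fractions \cite{Sc}. Let $n=d+1$, and write a rational point $(p_1/q,\dots,p_d/q)$ of the unit cube as the column $v=(p_1,\dots,p_d,q)^t$. A step of the \emph{Jacobi--Perron algorithm} is
\begin{equation}\label{JP}
v\longmapsto(v_2-a_1v_1,\ \dots,\ v_n-a_dv_1,\ v_1)^t,\qquad a_i=\lfloor v_{i+1}/v_1\rfloor .
\end{equation}
In \emph{Brun's algorithm} the coordinates are kept in increasing order. A step replaces $v_n$ by $v_n-av_{n-1}$, where $a=\lfloor v_n/v_{n-1}\rfloor$, and sorts the result. In both algorithms a zero first coordinate is deleted, and the process stops when one coordinate is left. The numbers $a_i$, respectively $a$, are the \emph{partial quotients}.

The statistics of these expansions, averaged over the denominator, are studied in \cite{BCLP}. We know of no earlier result that produces genuinely $d$-dimensional expansions with bounded partial quotients for each prescribed denominator. The points $(0,\dots,0,p/q)$ supplied by the case $d=1$ are degenerate, and there are fewer than $q$ of them.

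\section{Statement of the main results}

\begin{Th}\label{main}
Let $d\ge3$.
\begin{enumerate}
\item There is $A=A(d)$ such that, for every sufficiently large integer $q$, at least $q^{2(d+1)/3}$ primitive vectors $(p_1,\dots,p_d,q)$ with $0<p_i<q$ have all their Jacobi--Perron partial quotients at most $A$.
\item For every $\varepsilon>0$ there is $A=A(d,\varepsilon)$ such that, for every sufficiently large integer $q$, at least $q^{d-\varepsilon}$ primitive vectors $(p_1,\dots,p_d,q)$ with $0<p_1<\dots<p_d<q$ have all their Brun partial quotients at most $A$.
\end{enumerate}
In these expansions no coordinate vanishes before the last $O_d(1)$ steps.
\end{Th}

After enlarging $A$, every positive integer is therefore a denominator with partial quotients at most $A$, for both algorithms.

In \S\ref{words} we attach to each algorithm an open cone $C$ and a semigroup $\Gamma_A\subset GL_n(\Z)$ of matrices of expansions with partial quotients at most $A$. Theorem \ref{main} is a special case of the following local--global theorem.

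\begin{Th}\label{lg}
Let $d\ge3$. The constants $A$ in Theorem \ref{main} can be chosen so that the following holds. For every primitive nonnegative row $u_0\in\Z^n$, every primitive integer column $v_0\in C$ and every sufficiently large $q$, the equation
\[
u_0v=q,\qquad v\in\Gamma_Av_0,
\]
has at least $q^{2(d+1)/3}$ solutions in the Jacobi--Perron case, and at least $q^{d-\varepsilon}$ solutions in the Brun case.
\end{Th}

\begin{Rem}
Both theorems follow from a criterion for general semigroups, Theorem \ref{crit}. It requires an orbit of rows with growth exponent greater than $3$, which is impossible in $\Z^3$. For this reason $d=2$ is not settled here. We have not computed $A$.
\end{Rem}

\begin{Rem}
We work with a product set of words (an \emph{ensemble}) and replace one factor by the full lattice after the Cauchy--Schwarz inequality. This scheme is due to Bourgain and Kontorovich \cite{BK}. From Frolenkov and Kan \cite{FK} we take the device of an ensemble that factors at both ends on all scales, down to bounded ones, which makes spectral estimates unnecessary. Those papers bound the exponential sum in mean square. We bound its integral for an individual $q$. The results of \cite{Sh,Zh} are not used.
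\end{Rem}

\section{Notation}

Throughout, $n=d+1\ge4$. We write $|x|$ for the Euclidean norm, $|x|_1$ for the $\ell^1$ norm and $\|M\|$ for the operator norm. A matrix or vector is positive if all its entries are. The coordinates of $u\wedge u'$ are the $2\times2$ minors of the pair $u,u'$. The symbols $\PP$ and $\E$ denote probability and expectation. We put $e(x)=\exp(2\pi ix)$. The Ramanujan sum $c_r(m)=\sum_{(a,r)=1}e(am/r)$ satisfies $|c_r(m)|\le(r,m)$.

For a positive matrix $M$ let
\[
\Delta(M)=\max_{i,j,k,l}\log\frac{M_{ik}M_{jl}}{M_{il}M_{jk}} .
\]
This is the diameter, in Hilbert's projective metric, of the image of the nonnegative orthant. By Birkhoff's theorem \cite{Bi}, $M$ contracts that metric by the factor $\tanh(\Delta(M)/4)$, and a nonnegative invertible matrix does not expand it. Suppose that a product $W$ of nonnegative invertible matrices has positive factors $M_1,\dots,M_j$, in this order. Then $W$ is positive and
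\begin{equation}\label{birk}
\Delta(W)\le\Delta(M_j)\prod_{i<j}\tanh\bigl(\Delta(M_i)/4\bigr).
\end{equation}
If $\Delta(M)\le1$, then all the vectors $My/|My|_1$ with $y\ge0$, $y\ne0$, lie within $O(\Delta(M))$ of each other. In particular, the second singular value of $M$ is $O(\Delta(M)\|M\|)$.

\part{Preparation for the circle method}

\section{Expansions and matrices}\label{words}

For the Jacobi--Perron algorithm let $C=\{v:0<v_i<v_n\text{ for }i<n\}$. A \emph{digit} is a vector $a=(a_1,\dots,a_d)$ of nonnegative integers with $a_d\ge1$. The inverse of \eqref{JP} is $v=M(a)v'$, where
\begin{equation}\label{JPcol}
v_1=v'_n,\qquad v_{i+1}=v'_i+a_iv'_n\quad(1\le i\le d).
\end{equation}
On rows,
\begin{equation}\label{JProw}
uM(a)=(u_2,\ \dots,\ u_n,\ u_1+a_1u_2+\dots+a_du_n).
\end{equation}

For Brun's algorithm let $C=\{v:0<v_1<\dots<v_n\}$. A digit is a pair $(a,j)$ with $a\ge1$ and $1\le j<n$, where $j$ is the position of the remainder. The vector $M(a,j)v'$ is obtained by deleting $v'_j$ from $v'$ and appending $av'_n+v'_j$. On rows,
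\begin{equation}\label{Brow}
uM(a,j)=(u_1,\dots,u_{j-1},\ u_n,\ u_j,\dots,u_{n-2},\ au_n+u_{n-1}).
\end{equation}

In either case, if $M$ is the matrix of a digit and $v'$ and $Mv'$ both lie in $C$, then the algorithm applied to $Mv'$ produces this digit and the vector $v'$. For a word $w$ in the digits let $M_w$ be the product of their matrices. Let $E_w$ be the set of $v\in C$ such that $M_{w'}v\in C$ for every suffix $w'$ of $w$, including $w$ itself. For $v\in E_w$ the expansion of $M_wv$ is $w$ followed by the expansion of $v$.

Call $w$ \emph{full} if $E_w=C$. A concatenation of full words is full. Every Brun digit is full, and so is every Jacobi--Perron digit with $a_i<a_d$ for all $i<d$. We define
\[
\Gamma_A=\{M_w:\ w\text{ is full, with partial quotients at most }A\}.
\]
A matrix $\gamma\in\Gamma_A$ is determined by $\gamma v_0$, for any fixed $v_0\in C$. So $\Gamma_A$ has only $O(N^n)$ elements of norm at most $N$, and it is thin in $GL_n(\Z)$.

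\begin{Le}\label{gen}
For $A\ge2$ the semigroup $\Gamma_A$ contains a positive matrix, and the group it generates contains $SL_n(\Z)$.
\end{Le}
\begin{proof}
The Jacobi--Perron matrix $M(0,\dots,0,1)$ and the Brun matrix $M(1,1)$ are irreducible and have a nonzero diagonal entry. Hence their large powers are positive.

Let $I_{ij}$ be the matrix units. In the Jacobi--Perron case $M(a)=R(I+\sum a_iI_{in})$, where $R$ is a cyclic permutation matrix. Quotients of full digits give all the matrices $I+I_{in}$, hence $R$, and then all elementary matrices by conjugation. In the Brun case $M(a,j)=(I+aI_{n,n-1})R_j$, where $R_j$ permutes the coordinates $j,\dots,n$ cyclically. We obtain $I+I_{n,n-1}$ and all the $R_j$, and the latter generate the symmetric group.
\end{proof}

Up to a null set, $C$ is the union of finitely many \emph{chambers}, on each of which the coordinates are distinct and have a fixed order. For Brun's algorithm there is just one chamber. The next lemma records the classical properties of finite range and bounded distortion (compare \cite{Sc}).

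\begin{Le}\label{dist}
\begin{enumerate}
\item Every chamber is contained in $E_w$ or disjoint from it.
\item For each chamber $C'$ there is a full word $w(C')$ whose matrix is positive and maps $C$ into $C'$. These words can be given a common length.
\item Let $x$ be uniformly distributed on the section $v_n=1$ of $C$, and let $w$ be a word with which the expansion of $x$ begins with positive probability. This probability is $O_n(\|M_w\|^{-n})$. Conditionally on this event, the point of the section reached after $w$ has density $\asymp_n1$ on the section of $E_w$.
\end{enumerate}
\end{Le}
\begin{proof}
The first two assertions need a proof only for the Jacobi--Perron algorithm. Normalize $v'_n=1$. The coordinates of $M(a)v'$ are $1,a_1+v'_1,\dots,a_d+v'_d$. Their order depends only on $a$ and on the chamber of $v'$. This gives (1) by induction on the length of $w$.

For (2) we show that a full word can force any prescribed order on the coordinates $v_i$ with $i$ in a set $\mathcal I\subset\{1,\dots,d\}$. We use induction on $\max\mathcal I$. Take $a_d=d+1$ in the first digit. Put $a_{i-1}=0$ for the indices $i\in\mathcal I$ for which $v_i<v_1$ is required. For the other $i\in\mathcal I\setminus\{1\}$, let the $a_{i-1}$ be distinct integers in $[1,d]$, in the required order. Let all remaining entries be zero. It is left to order the coordinates $v'_{i-1}$ for the indices of the first kind, and this is the inductive hypothesis. Appending full words makes the matrices positive and the lengths equal.

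For (3), formulas \eqref{JProw} and \eqref{Brow} show that the last entry $q_w$ of the last row of $M_w$ is the largest entry of that row. The projective map defined by $M_w$ has Jacobian $(M_wv)_n^{-n}\asymp q_w^{-n}$ on the section. Finally, $M_w$ maps a chamber into $C$, where the last coordinate is the largest. Therefore
\begin{equation}\label{qw}
\|M_w\|\asymp_nq_w .\qedhere
\end{equation}
\end{proof}

\section{A general criterion}

Let $\Gamma\subset GL_n(\Z)$ be a semigroup of nonnegative matrices which generates a group containing $SL_n(\Z)$. Let $C$ be a cone of positive columns with $\Gamma C\subset C$. An \emph{alphabet} is a finite set of positive matrices $M\in\Gamma$ for which the sets $MC$ are pairwise disjoint. For example, distinct full words of equal length with positive matrices form an alphabet.

An alphabet $\A$ is a \emph{column alphabet of type $(\kappa,\epsilon)$} if, with $B=\max_{M\in\A}\|M\|$,
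\begin{equation}\label{col}
|\A|\ge B^{n-\epsilon},\qquad\Delta(M)\le B^{-\kappa}\quad(M\in\A).
\end{equation}

An alphabet $\B$ is a \emph{row alphabet} if there is a closed cone $K\ne\{0\}$ of nonnegative rows such that the cones $KM$, $M\in\B$, lie in $K$ and meet pairwise only at $0$. Its \emph{exponents} $\alpha,s$ are defined by
\begin{equation}\label{row}
|\B|=D^\alpha=\Lambda^s,\qquad D=\max_{M\in\B}\|M\|,\qquad\Lambda=\max_{M\in\B}\|M\|\,\|M^{-1}\|.
\end{equation}
If $K$ contains a nonzero integer row, then $\alpha\le n$. Indeed, the words of length $j$ send this row to $D^{\alpha j}$ distinct integer rows of norm $O(D^j)$.

\begin{Th}\label{crit}
Suppose that $\Gamma$ contains a row alphabet with exponents $\alpha>3$ and $s>1$, and a column alphabet of type $(\kappa,\epsilon)$, where
\begin{equation}\label{eps}
0<\kappa\le1,\qquad0<\epsilon\le\frac{\kappa\eta}{1000},\qquad\eta=\min\{1,\alpha-3,s-1\}.
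\end{equation}
Let $u_0\in K$ and $v_0\in C$ be primitive integer vectors. Then for every sufficiently large integer $q$,
\[
\#\{v\in\Gamma v_0:\ u_0v=q\}\ge q^{(\alpha+2n)/3-1-\epsilon}.
\]
\end{Th}

The next two sections construct such alphabets for our algorithms. The proof of the criterion begins in \S\ref{ens}.

\section{Column alphabets}

\begin{Le}\label{colex}
For each of the two algorithms there is $\kappa=\kappa(d)\in(0,1]$ with the following property. For every $\epsilon>0$ there are column alphabets of type $(\kappa,\epsilon)$, consisting of full words of equal length, with $B$ arbitrarily large.
\end{Le}
\begin{proof}
The positive constants $c_i$ below depend only on $d$. Let $m$ be the common length of the words $w(C')$. Let $w$ consist of the first $km$ digits of a random point, where $k$ is large.

By Lemma \ref{dist}, conditionally on any past, the next $m$ digits form one of the words $w(C')$ with probability at least $c_1$. Likewise, the next digit contains a partial quotient exceeding $t$ with probability $O(1/t)$, since this forces a coordinate to be less than $1/t$. Thus $\E\log\|M_w\|\le c_2k$.

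Apply Markov's inequality to $\log\|M_w\|$, and Chebyshev's inequality to the martingale differences counting the segments of the form $w(C')$. With probability at least $1/2$, we have $\log\|M_w\|\le4c_2k$ and at least $c_1k/2$ of the $k$ segments have this form. Such a matrix $M_w$ has at least $c_1k/2$ positive integer factors. So its norm is exponentially large in $k$, and $\Delta(M_w)\le e^{-c_3k}$ by \eqref{birk}.

For some $B_0$, those of these words with $B_0\le\|M_w\|<2B_0$ have total probability $\gg1/k$. By Lemma \ref{dist}(3) there are $\gg B_0^n/k$ of them. Append to each of them a word $w(C')$ with $C'\subset E_w$. We obtain distinct full words of equal length, with norms $\asymp B_0$. For large $k$ they satisfy \eqref{col} with $\kappa=\min\{1,c_3/(5c_2)\}$.
\end{proof}

\section{Row alphabets}

For Brun's algorithm the action on rows is again an explicit algorithm; see, for example, \cite{AL}. This allows us to reuse the alphabets just constructed.

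\begin{Le}\label{rowB}
For Brun's algorithm and $0<\epsilon\le\kappa/4$ there is a row alphabet with $\alpha\ge n-2\epsilon>3$ and $s>1$. Every nonzero nonnegative row is sent into its cone $K$ by a power of $M(1,1)$.
\end{Le}
\begin{proof}
Let $K^\circ=\{u:0<u_i<u_n\text{ for }i<n\}$, and let $\overline K$ be its closure. By \eqref{Brow} every digit maps $K^\circ$ into itself. The digit is determined by the image $u'$: the index $j$ is the position of the second largest coordinate, and $a=\lfloor u'_n/u'_j\rfloor$. Hence distinct words of equal length map $K^\circ$ to disjoint sets.

Fix a power $P$ of $M(1,1)$ so large that $\overline KP\subset K^\circ\cup\{0\}$. Take $\A$ from Lemma \ref{colex}, and put $K=\overline KP$ and $\B=\A P$. This is a row alphabet with $D\asymp B$. Each of its matrices has singular values $\sigma_1\ll B$ and $\sigma_2\ll B^{1-\kappa}$, and the product of all its singular values is $1$. Therefore
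\[
\sigma_1/\sigma_n=\sigma_1^2\sigma_2\cdots\sigma_{n-1}\ll B^{n-2\kappa}.
\]
Since $|\B|\ge B^{n-\epsilon}$, the exponents are as stated when $B$ is large.

Finally, apply $M(1,1)$ to a nonnegative row $n-1$ times. By \eqref{Brow}, the first $n-1$ coordinates are then earlier values of the last one, which never decreases. So the row lies in $\overline K$, and $P$ sends it into $K$.
\end{proof}

No such description of the dual Jacobi--Perron algorithm is used below. We restrict the digits so that they can be recovered from the row by division with remainder. The point is that the exponent can still be made strictly greater than $3$.

\begin{Le}\label{rowJP}
For the Jacobi--Perron algorithm with $d\ge3$ there is a row alphabet with $\alpha>3$ and $s>1$. Every nonzero nonnegative row is sent into its cone $K$ by a power of the matrix of one fixed full digit.
\end{Le}
\begin{proof}
Choose a large integer $k$, and then an integer $b_0=b_{-1}$ which is large in terms of $k$. Put $Z=4\sqrt k+1$. Consider the words of length $k$ whose $i$-th digit is $(0,\dots,0,y_i,x_i,b_i)$, where
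\begin{equation}\label{digits}
b_0\le b_i\le e^Zb_0,\qquad0\le x_i<\min(b_i,b_{i-1}),\qquad0\le y_i<\min(b_i,b_{i-2}).
\end{equation}
They are full, and their matrices are positive. Let
\[
K=\{u\ge0:\ b_0u_j\le u_{j+1}\le b_0^2u_j\text{ for all }j<n\}.
\]

Start from a nonzero row of $K$, and let $u$ be the row reached before the $i$-th digit. By \eqref{JProw} the new last coordinate is
\[
b_iu_n+x_iu_{n-1}+y_iu_{n-2}+u_1 .
\]
Inductively $u\in K$, $u_n\ge b_{i-1}u_{n-1}$ and $u_{n-1}\ge b_{i-2}u_{n-2}$. As $n\ge4$, it follows that
\[
0<u_1<u_{n-2},\qquad y_iu_{n-2}+u_1<u_{n-1},\qquad x_iu_{n-1}+y_iu_{n-2}+u_1<u_n .
\]
So the new ratio of the last two coordinates lies in $[b_i,b_i+1]$, which continues the induction. Moreover, three successive divisions with remainder recover $b_i,x_i,y_i$ and $u$ from the new row. Thus any set of our words is a row alphabet. The non-strict forms of the same inequalities hold when the initial row is $(0,\dots,0,1)$. By \eqref{qw} this gives
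\begin{equation}\label{normJP}
\|M_w\|\ll_n\prod_{i=1}^k(b_i+1)\le2\,b_1\cdots b_k .
\end{equation}

We now estimate $\Sigma=\sum_w(b_1\cdots b_k)^{-3}$ from below. Put $z_i=\log(b_i/b_0)$ and sum over $x_i,y_i$. The result is a Riemann sum, and as $b_0\to\infty$ it tends to
\[
\int_{[0,Z]^k}\exp\Bigl(-\sum_{i=1}^k(z_i-z_{i-1})^+-\sum_{i=1}^k(z_i-z_{i-2})^+\Bigr)dz ,
\]
where $z_0=z_{-1}=0$ and $t^+=\max(t,0)$. The integrand is at least
\[
\exp\Bigl(-3\sum_{i=1}^k(z_i-z_{i-1})^+\Bigr)
=e^{-3z_1-\frac32(z_k-z_1)}\prod_{i=2}^ke^{-\frac32|z_i-z_{i-1}|}.
\]
The function $e^{-3|t|/2}$ is $4/3$ times a symmetric probability density of variance $8/9$. By Kolmogorov's inequality, the random walk with these increments stays within $2\sqrt k$ of its starting point for $k$ steps with probability at least $1/2$. Restrict $z_1$ to $[2\sqrt k,2\sqrt k+1]$. We see that the integral is at least
\[
\tfrac12(4/3)^{k-1}e^{-9\sqrt k-3}.
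\]

Split the words into at most $kZ+1$ classes according to the integer part of $\sum z_i$. One class $\B$, on which $D_0\le b_1\cdots b_k\le eD_0$, satisfies
\[
|\B|\ge D_0^3\,(4/3)^ke^{-O(\sqrt k)} .
\]
By \eqref{normJP}, $|\B|>D^3$ when $k$ is large. The matrix of each digit and its inverse have norms $O_k(b_0)$, so $\Lambda\ll_kb_0^{2k}$. Since $|\B|\ge b_0^{3k}$, we have $s>1$ when $b_0$ is large.

Lastly, repeated application of the digit $(0,\dots,0,b_0)$ makes any nonzero nonnegative row positive. It then makes all its consecutive ratios at least $b_0$, and after that at most $b_0+1$.
\end{proof}

\section{The ensemble}\label{ens}

From here until the end of the proof of Theorem \ref{crit} we work under its hypotheses. Implied constants may depend on $\A,\B,K,u_0,v_0,\kappa,\epsilon$.

Let $\mathcal S$ be one of the two alphabets, and let $L$ be large. Let $J$ be the largest integer with $2^J\le L/3$. Divide the positions $1,\dots,L$ into consecutive segments of lengths
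\[
1,\ 2,\ 4,\ \dots,\ 2^{J-1},\quad L-2^{J+1}+2,\quad2^{J-1},\ \dots,\ 4,\ 2,\ 1 .
\]
The middle length lies between $2^J$ and $6\cdot2^J$. The logarithms of the entries of a product of $\ell$ letters lie in an interval of length $O(\ell)$. So there is a set $\Xi_\ell\subset\mathcal S^\ell$, with $|\Xi_\ell|\gg\ell^{-2n^2}|\mathcal S|^\ell$, on which each entry of the product varies by a factor of at most $e^{1/\ell}$. The \emph{ensemble} $\Omega(\mathcal S,L)$ is the product of the sets $\Xi_\ell$ over the segments, with the uniform probability measure.

\begin{Le}\label{enslem}
\begin{enumerate}
\item As a word runs over the ensemble, each entry of the product over a fixed union of consecutive segments varies by a factor of at most $e^5$. This remains true if a fixed nonnegative matrix is inserted between two segments.
\item The letters in the segments meeting the first $j$ or the last $j$ positions are independent of the other letters. Their joint law is at most $\exp(O(\log^22j))$ times the uniform law.
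\end{enumerate}
\end{Le}
\begin{proof}
Entrywise inequalities are preserved under multiplication by nonnegative matrices, and the sum of $1/\ell$ over the segments is less than $5$. This proves (1). In (2) there are $O(\log2j)$ segments, each of length at most $6j$.
\end{proof}

\section{A connecting matrix}

The moduli and frequencies of bounded size will be handled by one extra factor, placed far from both ends of an ensemble. Fix a positive matrix $P\in\Gamma$. Let $\lambda>1$ be its Perron eigenvalue, and let $\mathbf l,\mathbf r$ be positive left and right eigenvectors with $\mathbf l\mathbf r=1$. Put $\Pi=\mathbf r\mathbf l$, so that $\lambda^{-k}P^k\to\Pi$.

\begin{Le}\label{conn}
Let $m\ge2$ and $\delta>0$. For every sufficiently large real $c$ and every $\sigma\in SL_n(\Z/m\Z)$ there is $G=G(c,\sigma)\in\Gamma$ with
\[
G\equiv\sigma\pmod m,\qquad e^{c-\delta}\Pi\le G\le e^{c+\delta}\Pi\quad\text{entrywise}.
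\]
\end{Le}
\begin{proof}
For $W\in\Gamma$ put $\chi(W)=\log(\mathbf lW\mathbf r)$, so that $\Pi W\Pi=e^{\chi(W)}\Pi$. We claim that these numbers generate a dense subgroup of $\R$. Suppose that the subgroup is discrete. Its elements
\[
\chi(WP^kW')-k\chi(P)-\chi(W)-\chi(W')
\]
tend to zero, so they vanish for large $k$. This means that $\mathbf lW(P^k-\lambda^k\Pi)W'\mathbf r=0$. The linear span of $\Gamma$ is an algebra containing the inverses of the elements of $\Gamma$. It therefore contains $SL_n(\Z)$, and so all matrices. Letting $W,W'$ run over a finite spanning set, we get $P^k=\lambda^k\Pi$ for large $k$. This is impossible, since $\Pi$ has rank one.

Let $\nu=|GL_n(\Z/m\Z)|$. A closed subsemigroup of a compact group is a subgroup. Hence the finite sums of the numbers $\nu\chi(W)$ are dense modulo $\nu\log\lambda$. For the same reason some $W_0\in\Gamma$ is congruent to $\sigma$. If $\nu\mid k$, the matrix
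\[
P^kW_0P^k(W_1P^k)^\nu\cdots(W_jP^k)^\nu
\]
is congruent to $\sigma$. For large $k$ it lies between $e^{c'-\delta/2}\Pi$ and $e^{c'+\delta/2}\Pi$, where
\[
c'\equiv\chi(W_0)+\nu\chi(W_1)+\dots+\nu\chi(W_j)\pmod{\nu\log\lambda}.
\]
Finitely many such matrices give values of $c'$ that are $\delta/2$-dense modulo $\nu\log\lambda$. Since $\Pi P=\lambda\Pi$, multiplying them by powers of $P^\nu$ covers all large $c$.
\end{proof}

\part{Estimates of exponential sums and integrals}

\section{The parameters and the exponential sum}\label{par}

Let $Q_0$ be a large power of $2$, to be fixed at the end, and let $q$ be large in terms of $Q_0$. Put $\xi=\frac1{2\alpha}+\frac16$. Then
\begin{equation}\label{xi}
\xi<\tfrac13,\qquad\xi\alpha\ge1+\eta/6 .
\end{equation}

Let $L$ be the largest integer with $D^L\le q^\xi$. For a random word of $\Omega(\B,L)$, with product $W$, put $u=u_0W$. By Lemma \ref{enslem} and the positivity of the letters, there is a number $X\ll q^\xi$ such that all coordinates of $u$ are always $\asymp X$.

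Put $Y=q/X$, and let $L'$ be the largest integer with $B^{L'}\le Y/\log q$. Take an independent random word of $\Omega(\A,L')$ and cut it after its middle segment. Let $W',W''$ be the products of the two pieces. The number $uW'\Pi W''v_0$ is $O(q/\log q)$ and varies by a factor of at most $e^{10}$. So there is a number $c$, tending to infinity with $q$, such that always
\begin{equation}\label{z0}
e^{-21}\le z_0\le e^{-1},\qquad\text{where }z_0=e^c\,uW'\Pi W''v_0/q .
\end{equation}

Apply Lemma \ref{conn} with $m=Q_0!$ and $\delta=Q_0^{-5}$, taking for $G$ the first suitable matrix in some enumeration of $\Gamma$. Choose $t\in[0,22]$ and $\sigma\in SL_n(\Z/m\Z)$ uniformly, independently of each other and of the words. Define
\[
v=W'\,G(c+t,\sigma)\,W''v_0,\qquad S(\theta)=\E\,e(\theta uv).
\]
The vectors $u$ and $v$ are independent, positive and primitive, and
\begin{equation}\label{size}
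uv/q=z_0e^t\bigl(1+O(Q_0^{-5})\bigr),\qquad|v|\asymp Y .
\end{equation}
\emph{The constants here, and in all the estimates below, do not depend on $Q_0$.}

Distinct words give distinct rows $u$. For fixed $G$, distinct words give distinct columns $v$. So by Lemma \ref{enslem}(2),
\begin{equation}\label{atoms}
\max_z\PP(u=z)\le q^{-\xi\alpha+o(1)},\qquad\max_z\PP(v=z\mid G)\le Y^{-n+\epsilon}q^{o(1)} .
\end{equation}

Our aim is a lower bound for
\begin{equation}\label{circle}
q\,\PP(uv=q)=q\int_0^1S(\theta)e(-q\theta)\,d\theta .
\end{equation}
Let $\MM(Q)\subset\R/\Z$ be the union of the arcs $|\theta-a/r|\le Q/q$ with $r\le Q$ and $(a,r)=1$. Let $Q_1$ be the largest power of $2$ not exceeding $q^{\kappa/400}$. The arcs of $\MM(Q_1)$ are disjoint. We denote the complement of $\MM(Q_1)$ by $\mm$.

Fix a Schwartz function $\Psi\ge0$ on $\R^n$ which is at least $1$ on a sufficiently large fixed ball about the origin, and whose Fourier transform is supported in the unit ball. By Poisson summation,
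\begin{equation}\label{poisson}
\sum_{y\in\Z^n}\Psi(y/Z)e(xy)=Z^n\sum_{z\in\Z^n}\widehat\Psi\bigl(Z(z-x)\bigr).
\end{equation}
In particular, suppose that $b$ runs over distinct points of $(\R/\Z)^n$ of order at most $2Q$, and that $y$ runs over the integer points of a cube of side $Z\gg Q^2$. The points $b$ are $(2Q)^{-2}$-separated, and \eqref{poisson} gives the large sieve inequality
\begin{equation}\label{sieve}
\sum_y\Bigl|\sum_bc_be(by)\Bigr|^2\ll Z^n\sum_b|c_b|^2 .
\end{equation}

\section{Coincidences between rows}

Congruences determine the first letters of the word defining $u$, and the direction of $u$ determines its last letters.

\begin{Le}\label{coll}
Let $k\mid r$ and $0<\rho\le1$. Let $y$ be an integer row which is primitive modulo $r$, and let $z\ne0$ be a real row. Then for every $\tau>0$,
\begin{multline*}
\PP\bigl(u\wedge y\equiv0\ (\mathrm{mod}\ r),\ \ u\equiv y\ (\mathrm{mod}\ k),\ \ \sin\angle(u,z)\le\rho\bigr)\\
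\ll_\tau(r/\rho)^\tau\Bigl(\max(k,\sqrt r)^{-\alpha}\rho^s+q^{-\xi\alpha}\Bigr).
\end{multline*}
\end{Le}
\begin{proof}
By compactness, the sine of the angle between nonzero rows of $KM$ and $KM'$ is at least some $c_0>0$ whenever $M\ne M'$. Let $j,j'$ be the largest integers in $[0,L]$ with
\[
|u_0|D^j<\max(k/2,\sqrt r),\qquad2\rho\Lambda^{j'}<c_0,
\]
each being taken as $0$ if there is no such integer. Consider two words of $\B^L$ whose rows satisfy the three conditions, and which agree outside their first $j$ and last $j'$ letters. We show that they are equal.

The sine of the angle between the two rows is at most $2\rho$. A matrix $M$ decreases the sine of an angle by a factor of at most $\|M\|\|M^{-1}\|$. If the last position at which the words differ were among the last $j'$, the sine would be at least $c_0\Lambda^{-j'}>2\rho$. So the words agree after their first $j$ letters.

Suppose that $j\ge1$, and let $x,x'$ be the rows obtained from $u_0$ by the first $j$ letters. Cancelling the common unimodular factor gives $x\equiv x'\pmod k$ and $x\wedge x'\equiv0\pmod r$. By the choice of $j$, either $|x-x'|<k$ or $|x\wedge x'|<r$. Both rows are primitive and positive, so $x=x'$ in either case. Hence the words coincide.

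For independent uniform letters in these positions, the conditional probability of the event is therefore at most $|\B|^{-\min(L,j+j')}$. It remains to use \eqref{row} and Lemma \ref{enslem}(2), noting that $j+j'\ll\log(2r/\rho)$.
\end{proof}

From now on $u'$ is an independent copy of $u$. We write $\varphi$ for the angle between $u$ and $u'$, and $\dd$ for the greatest common divisor of the coordinates of $u\wedge u'$. If $r\mid\dd$, then $u\equiv\mu u'\pmod r$ for a unit $\mu$. Summing Lemma \ref{coll}, with $k=r$, over $\mu$ gives
\begin{equation}\label{proj}
\PP(r\mid\dd,\ \sin\varphi\le\rho)\ll_\tau(r/\rho)^\tau\bigl(r^{1-\alpha}\rho^s+rq^{-\xi\alpha}\bigr).
\end{equation}

Two more remarks will each be used twice. First, let $a/r$ and $a'/r'$ be reduced fractions. Since $u,u'$ are primitive,
\begin{equation}\label{rat}
\frac aru\equiv\frac{a'}{r'}u'\pmod{\Z^n}\quad\Longleftrightarrow\quad r=r',\quad r\mid\dd,\quad a'\equiv\mu a\pmod r .
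\end{equation}
Second, let $u\ne u'$, so that $\varphi\ne0$. The real pairs $(\beta,\beta')$ with $|\beta u-\beta'u'|\le1/Y$ form an ellipse, for which
\begin{equation}\label{ell}
\text{area}\ll\frac1{q^2\sin\varphi},\qquad|\beta|,\,|\beta'|\ll\frac1{q\sin\varphi}.
\end{equation}

\section{The main term}

Fix a smooth even function $\psi$ with $0\le\psi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
\[
\omega(\theta)=\sum_{r\le Q_0}\ \sum_{a\in\Z,\ (a,r)=1}\psi\Bigl(\frac q{Q_0}\Bigl(\theta-\frac ar\Bigr)\Bigr).
\]

\begin{Le}\label{major}
If $Q_0$ is large enough, then $\displaystyle q\int_0^1\omega(\theta)S(\theta)e(-q\theta)\,d\theta\ge\frac1{30}$.
\end{Le}
\begin{proof}
The left side equals
\[
\E\sum_{r\le Q_0}c_r(uv-q)\,Q_0\widehat\psi\bigl(Q_0(uv/q-1)\bigr).
\]
By \eqref{size}, replacing $uv/q$ by $z_0e^t$ in the argument of $\widehat\psi$ costs $O(1/Q_0)$. Now fix both words. The sum over $r$ depends only on $\sigma$, and the other factor depends only on $t$.

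By \eqref{z0} the interval $[z_0,e^{22}z_0]$ contains $[1/e,e]$ and lies in $[e^{-21},e^{21}]$. So the mean of the second factor is
\[
\frac1{22}\int_{z_0}^{e^{22}z_0}Q_0\widehat\psi\bigl(Q_0(z-1)\bigr)\frac{dz}z=\frac1{22}+O\Bigl(\frac1{Q_0}\Bigr).
\]

Modulo $Q_0!$, the number $uv$ is distributed as the first coordinate $y_1$ of a uniform primitive vector. Hence $\E\,c_r(uv-q)$ is multiplicative in $r$. It vanishes for $r=p^j$ with $j\ge2$, because the law of $y_1$ is invariant under adding $p^{j-1}$. For $r=p$ it equals $-c_p(q)/(p^n-1)$, which is at most $p^{1-n}$ in absolute value. So the mean of the first factor is at least $1-\sum_{r\ge2}r^{-3}>3/4$. Since $3/88>1/30$, the lemma follows.
\end{proof}

\section{The intermediate arcs}

\begin{Le}\label{middle}
For $Q_0\le Q\le Q_1/2$,
\[
q\int_{\MM(2Q)\setminus\MM(Q)}|S(\theta)|\,d\theta\ll Q^{-\eta/3}.
\]
\end{Le}
\begin{proof}
Let $\mathcal R$ be the domain of integration, and write $|S(\theta)|=\zeta(\theta)S(\theta)$ with $|\zeta|=1$. The left side is $\E F(v)$, where
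\[
F(v)=q\int_{\mathcal R}\zeta(\theta)\,\E_ue(\theta uv)\,d\theta=\sum_be(bv)\,f_b(v/Y).
\]
Here $b$ runs over the points of $(\R/\Z)^n$ of order at most $2Q$, and
\[
f_b(x)=q\sum_{a/r,\ r\le2Q}\ \int_{|\beta|\le2Q/q}(\zeta\1_{\mathcal R})\Bigl(\frac ar+\beta\Bigr)\,\E_u\bigl[\1_{au/r\equiv b}\,e(\beta Yux)\bigr]\,d\beta .
\]
We have $\sum_b|f_b|\ll Q^3$ and $\sum_b|\nabla f_b|\ll Q^4$. Put $\Phi=\sum_b|f_b|^2$. Then
\begin{equation}\label{lip}
\Phi(x)-\Phi(x')\ll Q^{-3}\qquad\text{whenever }|x-x'|\ll Q^{-10}.
\end{equation}

\emph{Step 1: the two ends of $v$.} Let $j$ be the least number of the form $2^i-1$ with $B^{\kappa j}\ge Q^{20}$. Then $B^j\ll Q^{40/\kappa}\le q^{1/10}$, whereas $B^{L'/6}\ge q^{1/9}$. So the first $j$ positions of $\Omega(\A,L')$, and also the last $j$, form a union of segments other than the middle one. Accordingly we write
\[
v=hgy,
\]
where $h$ is the product of the first $j$ letters and $y$ is the product of the last $j$ letters applied to $v_0$. The factors $h,g,y$ are independent.

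Each of the vectors $y$ and $hv_0$ is uniformly distributed on $\mathcal N\gg B^{(n-2\epsilon)j}$ integer points. Their coordinates are $\asymp Y_1$ and $\asymp H$ respectively, for some $Y_1,H\ll B^j$. As $\mathcal N\ll Y_1^n$ and $\mathcal N\ll H^n$, we have
\begin{equation}\label{ends}
Y_1,\,H\gg Q^{18},\qquad Y_1^n/\mathcal N,\ H^n/\mathcal N\ll B^{2\epsilon j}\ll Q^{80\epsilon/\kappa}.
\end{equation}

\emph{Step 2: the average over $y$.} Fix $h$ and $g$. The matrix $hg$ is nonnegative and $|hgy|\asymp Y$, so $\|hg\|\asymp Y/Y_1$. Enclose the values of $y$ in a box $\mathcal Y=[c'Y_1,c''Y_1]^n$ with constants $c',c''>0$, and divide it into cubes of side $\asymp Q^{-10}Y_1$.

On each cube we may freeze the coefficients $f_b(hgy/Y)$, changing $F$ by $O(Q^{-6})$. The points $bhg$ are distinct and have order at most $2Q$, since $hg$ is unimodular. So \eqref{sieve} and \eqref{lip} give
\[
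\E_y|F(hgy)|^2\ll\frac{Y_1^n}{\mathcal N}\Bigl(Y_1^{-n}\int_{\mathcal Y}\Phi(hgy/Y)\,dy+Q^{-3}\Bigr).
\]
By \eqref{birk} and \eqref{col} we have $\Delta(h)\le Q^{-20}$. Therefore
\[
\frac{hgy}Y=\ell(y)\frac{hv_0}{|hv_0|_1}+O(Q^{-20}),\qquad\ell(y)=\frac{|hgy|_1}Y .
\]
On $\mathcal Y$ the function $\ell$ is a linear form with values $\asymp1$, and its largest coefficient is $\asymp1/Y_1$. So it has a bounded density under the uniform measure on $\mathcal Y$. Hence
\[
Y_1^{-n}\int_{\mathcal Y}\Phi(hgy/Y)\,dy\ll\int_{\ell\asymp1}\Phi\Bigl(\ell\,\frac{hv_0}{|hv_0|_1}\Bigr)d\ell+Q^{-3}.
\]

\emph{Step 3: the average over $h$.} Extend the sum over the points $hv_0$ to all integer points with coordinates $\asymp H$. By \eqref{lip} and \eqref{ends} this sum may be replaced by an integral. Passing to polar coordinates, we obtain
\begin{equation}\label{dom}
\E|F(v)|^2\ll Q^{160\epsilon/\kappa}\Bigl(\int_{\R^n}\Psi\Phi\,dx+Q^{-3}\Bigr).
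\end{equation}

\emph{Step 4: the integral.} Expand the squares $|f_b|^2$ and integrate over $x$. Only pairs of fractions satisfying \eqref{rat} occur, and for given $u,u',r$ there are at most $r$ such pairs. The support of $\widehat\Psi$ imposes $|\beta u-\beta'u'|\le1/Y$. By \eqref{ell} and the bound $|\beta|\le2Q/q$, these pairs $(\beta,\beta')$ have measure $\ll q^{-2}\min(Q,1/\sin\varphi)$. This is also true when $u=u'$.

If $r\le Q$, the definition of $\mathcal R$ gives $|\beta|>Q/q$, which forces $\sin\varphi\ll1/Q$. Thus
\[
\int\Psi\Phi\ll\sum_{Q<r\le2Q}r\,\E\Bigl[\1_{r\mid\dd}\min\Bigl(Q,\frac1{\sin\varphi}\Bigr)\Bigr]
+Q\sum_{r\le Q}r\,\PP\Bigl(r\mid\dd,\ \sin\varphi\ll\frac1Q\Bigr).
\]
Apply \eqref{proj} with dyadic values $\rho\ge1/Q$. Since $\alpha>3$, $s>1$ and $\xi\alpha>1$, the right side is
\[
\ll_\tau Q^{2\tau}\bigl(Q^{3-\alpha}+Q^{1-s}+Q^4/q\bigr)\ll Q^{-\eta+2\tau}.
\]
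By \eqref{eps} we have $160\epsilon/\kappa\le0.16\eta$. For small $\tau$ the lemma now follows from \eqref{dom} and the Cauchy--Schwarz inequality.
\end{proof}

\section{The minor arcs}

Here we keep the factor $e(-q\theta)$ and sum it over the numerators of the fractions, as in Kloosterman's refinement of the circle method.

\begin{Le}\label{minor}
As $q\to\infty$, $\displaystyle\ q\int_\mm S(\theta)e(-q\theta)\,d\theta\to0$.
\end{Le}
\begin{proof}
Denote this quantity by $\mathcal I$. Apply the Cauchy--Schwarz inequality in $v$, and then \eqref{atoms} and \eqref{poisson}. This gives
\begin{equation}\label{cs}
|\mathcal I|^2\le q^{\epsilon+o(1)}\,\E|\mathcal K(u,u')|,
\end{equation}
where
\[
\mathcal K(u,u')=q^2\iint_{\mm\times\mm}e\bigl(q(\theta'-\theta)\bigr)\sum_{z\in\Z^n}\widehat\Psi\bigl(Y(z-\theta u+\theta'u')\bigr)\,d\theta\,d\theta' .
\]

An integer point outside the real span of $u,u'$ is at distance $\gg X^{-2}$ from that span, because its exterior product with an integer basis $u$ or $u,u'$ is a nonzero integer vector. By \eqref{xi}, $X^2=o(Y)$. Hence only points $z$ of the span contribute.

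\emph{The case $u=u'$.} Here $z$ is an integer multiple of $u$, and $\theta-\theta'$ lies within $O(1/q)$ of an integer. So $\mathcal K\ll q$. By \eqref{atoms} this case contributes at most $q^{1-\xi\alpha+o(1)}$ to $\E|\mathcal K|$.

\smallskip
Now let $u\ne u'$. By \eqref{rat} we may write
\[
\theta=\frac ar+\beta,\qquad\theta'=\frac{\mu a}r+\beta',\qquad r\mid\dd,\quad(a,r)=1 .
\]
Then $\mathcal K$ is a sum over $r$ and $a\bmod r$ of integrals over the ellipse \eqref{ell}. Since $\dd\le|u\wedge u'|$, we have
\begin{equation}\label{rs}
r\ll X^2\sin\varphi .
\end{equation}

\emph{The terms with $r\le Q_1$.} The condition $\theta\in\mm$ gives $|\beta|>Q_1/q$, so that $\sin\varphi\ll1/Q_1$. Each $r$ contributes $O(r/\sin\varphi)$ to $\mathcal K$. Divide the range of $\sin\varphi$ dyadically and use \eqref{proj} and \eqref{rs}. The contribution to $\E|\mathcal K|$ is at most
\[
q^{o(1)}\sum_{r\le Q_1}\bigl(r^{2-\alpha}Q_1^{1-s}+rX^2q^{-\xi\alpha}\bigr)\le q^{o(1)}\bigl(Q_1^{1-s}+q^{1-\xi\alpha}\bigr),
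\]
because $Q_1^2X^2=o(q)$.

\emph{The terms with $r>Q_1$.} The fractions $a/r$ and $\mu a/r$ are at distance at least $1/(rQ_1)$ from every fraction with denominator at most $Q_1$. On the other hand, \eqref{ell} and \eqref{rs} give
\[
|\beta|+|\beta'|+\frac{Q_1}q\ll\frac{Q_1X^2}{rq}=o\Bigl(\frac1{rQ_1}\Bigr).
\]
So the conditions $\theta,\theta'\in\mm$ hold automatically, and the integral over $(\beta,\beta')$ does not depend on $a$. The sum over $a$ equals $c_r(q(\mu-1))$. Thus each $r$ contributes
\[
\ll\frac{(r,q(\mu-1))}{\sin\varphi}.
\]

Write the numerator as $fk$, where $f$ is its greatest common divisor with $q$. Then $k\mid\mu-1$, so $u\equiv u'\pmod k$. Since $u\ne u'$, this forces $k\ll X$.

There are $q^{o(1)}$ choices for the divisor $f$ of $q$ and for dyadic ranges $r\asymp R$, $k\asymp T$, $\sin\varphi\asymp\rho$. These satisfy $R\gg Q_1$, $T\ll X$ and $R/\rho\ll X^2$. For each choice, the sum of $fk$ over the pairs $(k,r)$ with $fk\mid r$ is $O(TR)$. By Lemma \ref{coll}, the contribution of one choice to $\E|\mathcal K|$ is at most
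\[
q^{o(1)}\frac{TR}\rho\Bigl(\max(T,\sqrt R)^{-\alpha}\rho^s+q^{-\xi\alpha}\Bigr)
\le q^{o(1)}\bigl(Q_1^{(3-\alpha)/2}+X^3q^{-\xi\alpha}\bigr).
\]
Here we used $TR\le\max(T,\sqrt R)^3$, $\alpha>3$ and $s>1$.

\smallskip
Since $X^3\ll q$, the three cases and \eqref{xi} together give
\[
\E|\mathcal K|\le q^{o(1)}\bigl(Q_1^{-\eta/2}+q^{-\eta/6}\bigr)\le q^{-\kappa\eta/800+o(1)} .
\]
The lemma follows from \eqref{cs} and \eqref{eps}.
\end{proof}

\section{The proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{crit}]
The function $\omega$ takes values in $[0,1]$, equals $1$ on $\MM(Q_0)$ and vanishes on $\mm$. Insert Lemmas \ref{major} and \ref{minor} into \eqref{circle}, and sum Lemma \ref{middle} over $Q=Q_0,2Q_0,\dots,Q_1/2$. We obtain
\[
q\,\PP(uv=q)\ge\frac1{30}-O\bigl(Q_0^{-\eta/3}\bigr)-o(1).
\]
The implied constant does not depend on $Q_0$. So we may fix $Q_0$ in such a way that $\PP(uv=q)\ge1/(60q)$ for all large $q$.

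The same inequality holds conditionally on some value of $G$. For this value, distinct pairs of words give distinct vectors $WW'GW''v_0\in\Gamma v_0$, by the definition of an alphabet. By \eqref{atoms}, the number of these vectors on which $u_0$ takes the value $q$ is at least
\[
q^{\xi\alpha-1-o(1)}Y^{n-\epsilon}\ge q^{\xi\alpha+(1-\xi)(n-\epsilon)-1-o(1)} .
\]
Since $\alpha\le n$ and $0<\xi<1/3$, this exceeds $q^{(\alpha+2n)/3-1-\epsilon}$ for large $q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lg}]
For the Jacobi--Perron algorithm, take the row alphabet of Lemma \ref{rowJP}. Then take a column alphabet from Lemma \ref{colex} whose $\epsilon$ satisfies \eqref{eps} and $\epsilon\le(\alpha-3)/3$. This is possible because $\kappa$ depends only on $d$. The exponent in Theorem \ref{crit} is then at least $2n/3$.

For Brun's algorithm, take a row alphabet from Lemma \ref{rowB} with $\alpha\ge n-\varepsilon$. Then take a column alphabet whose $\epsilon$ satisfies \eqref{eps} and $\epsilon\le\varepsilon/2$. The exponent is at least $d-\varepsilon$.

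In both cases let $A\ge n$ bound the partial quotients in the two alphabets and in the fixed digit of Lemma \ref{rowB} or \ref{rowJP}. This choice does not involve $u_0$ or $v_0$. By Lemma \ref{gen}, the semigroup $\Gamma_A$ satisfies the hypotheses of Theorem \ref{crit}. Choose $\gamma_0\in\Gamma_A$ with $u_0\gamma_0\in K$, and apply that theorem to $u_0\gamma_0$ and $v_0$. Multiplying its solutions by $\gamma_0$ gives the required vectors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{lg} with $u_0=(0,\dots,0,1)$ and $v_0=(1,2,\dots,n)^t$. Each solution is a primitive vector of $C$ with last coordinate $q$. Its expansion consists of a full word with partial quotients at most $A$, during which the vector stays in $C$, followed by the expansion of $v_0$. The latter has $O_d(1)$ steps, and its partial quotients are at most $n\le A$.
\end{proof}

\end{document}
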